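\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\cf}{\mathcal{F}}
\newcommand{\cs}{\mathcal{S}}
\newcommand{\cl}{\mathcal{L}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\cg}{\mathcal{G}}
\newcommand{\ce}{\mathcal{E}}
\newcommand{\ci}{\mathcal{I}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Et}{E_{\mathrm{top}}}
\newcommand{\Eg}{E_{\mathrm{geo}}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\bproof}{\noindent{\it Proof: }}
\newcommand{\eproof}{\ q.~e.~d. \vspace{0.2in}}
\begin{document}

\title{Homological Mirror Symmetry for Kodaira Surfaces and Lagrangian Torus Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

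\begin{abstract}
We prove the Kontsevich--Soibelman conjecture for Lagrangian torus bundles with a Lagrangian section over a closed aspherical spin base: the Fukaya category is equivalent to the derived category of the rigid analytic mirror. The mirror need not be algebraic. The Fukaya category is split-closed, and its objects include finite unions of Lagrangian sections with bounding cochains. Every complex of coherent sheaves is found as a summand of such an object by solving a Maurer--Cartan equation. As an application, the primary Kodaira surface is its own mirror image in the homological sense.
\end{abstract}

\section{Introduction}

Mirror symmetry beyond K\"ahler geometry can be studied at two levels. At the first, following Merkulov \cite{Mer}, one compares the differential Gerstenhaber algebras that control extended deformations. Poon \cite{Poon} made this comparison for primary Kodaira surfaces, and found that the mirror of the complex structure is a symplectic structure on the same four-manifold. At the second level, Kontsevich's homological mirror symmetry \cite{Kon}, one compares the categories that are being deformed. This paper concerns the second level.

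Kontsevich and Soibelman \cite{KS} gave it a precise form for torus bundles. A closed integral affine manifold $Q$ determines a symplectic manifold $X=T^*Q/T^*_\ZZ Q$ and a rigid analytic space $Y$ over the Novikov field. Every Lagrangian torus bundle with a Lagrangian section has this form. Their conjecture is that the Fukaya category of $X$ is equivalent to the bounded derived category $D^b(Y)$ of coherent sheaves. For work on tori, see \cite{PZ} \cite{Fukaya} \cite{AS}. The strongest general result is due to Abouzaid \cite{Ab1} \cite{Ab2}: the Fukaya category of embedded Lagrangians bounding no holomorphic discs embeds fully faithfully in $D^b(Y)$.

This leaves the question of whether every coherent sheaf has a mirror. When $Y$ is projective, the powers of an ample line bundle split-generate $D^b(Y)$, so it is enough to find their mirrors. A Kodaira surface or a general torus has no ample line bundle. Our first result requires none.

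\

\noindent{\bf Main Theorem I.\ } Let $Q$ be a closed, connected, oriented, spin and aspherical integral affine manifold. There is an equivalence
\[
D\cf(X)\simeq D^b(Y)
\]
sending the zero section to the structure sheaf. Every object is a direct summand of a finite union of Hamiltonian deformations of the zero section, equipped with a bounding cochain.

\

Here $D\cf(X)$ is the split-closed Fukaya category of Definition \ref{def fuk}. Its objects are the embedded Lagrangians considered by Abouzaid, the fibres with unitary rank-one local systems, and the unions of sections in the statement. The last of these are immersed branes in the sense of Akaho and Joyce \cite{AJ}. The hypotheses hold whenever $Q$ is a nilmanifold. The proof is completed in Theorems \ref{sections} and \ref{branes}. The second result lifts Poon's self-mirror theorem to categories.

\

\noindent{\bf Main Theorem II.\ } For $k\geq 1$ and $a_1,a_2>0$, let $Y$ be the quotient of $(\Lambda^*)^2$ by
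\[
(z,w)\mapsto (T^{a_1}z,z^kw),\qquad (z,w)\mapsto (z,T^{a_2}w).
\]
This is the primary Kodaira surface of degree $k$ over the Novikov field $\Lambda$. There is an invariant symplectic form on the smooth manifold underlying the complex Kodaira surface of degree $k$ whose Fukaya category is equivalent to $D^b(Y)$. This Fukaya category contains every closed embedded graded Lagrangian surface.

\

This is proved in Section \ref{kodaira}. The key ingredient in both results is Theorem \ref{doubling}. It presents any complex of coherent sheaves as a summand of a small Maurer--Cartan deformation of a trivial bundle. Smallness is measured with weight functions on $Q$, and the differentials of the weights are the Lagrangian sections we need. The deformation is not nilpotent, which is why it reaches beyond the triangulated category generated by the zero section.

Several ideas are borrowed. Theorem \ref{doubling} is a non-archimedean relative of Block's description of coherent sheaves by superconnections \cite{Block}. Its proof combines twisted complexes \cite{TT} with a doubling in the spirit of Mather \cite{Mather} and Guillermou \cite{Gui}. The mirror functor is a version of Abouzaid's. Its convergence rests, as in \cite{Ab2}, on an inequality of reverse isoperimetric type \cite{GS}, which we need uniformly in the number of inputs. The control of Hamiltonian perturbations follows Ambrosioni \cite{Amb}; see \cite{ABC} for related approximation results in filtered Fukaya categories. The use of duality in Section \ref{embedded} is reminiscent of automatic generation \cite{PS}. Work of Abouzaid, Auroux, Katzarkov and Orlov on the Kodaira--Thurston manifold is announced in the references of \cite{BGS}; we have not seen it.

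We do not claim that embedded Lagrangians alone suffice. Nor do we treat bounding cochains on immersed Lagrangians other than unions of sections. We use the standard transversality, compactness, gluing and orientation theory of the Floer equation in the absence of bubbling \cite{Seidel} \cite{Ab1}. No virtual technique is involved.

\section{Twisted Complexes on the Mirror}

This section contains no Floer theory. We describe $D^b(Y)$ by \v Cech cochains with a valuation, and prove two facts about this description.

\subsection{Valued complexes}

Let $\Lambda$ be the field of series $\sum c_jT^{a_j}$ with $c_j\in\CC$ and real $a_j\to\infty$. Its valuation $\nu$ is the lowest exponent, and $\Lambda_0=\{\nu\geq0\}$. A valued space is a $\Lambda$-vector space $C$ with a complete valuation $\nu$. We write $C_{>a}=\{\nu>a\}$, and put $\nu(t)=\inf_x(\nu(tx)-\nu(x))$ for a linear map $t$.

\begin{definition}
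A valued complex $(C,\partial)$ is $c$-acyclic if every cocycle $z$ equals $\partial y$ with $\nu(y)\geq\nu(z)-c$. A chain map is a $c$-equivalence if its cone is $c$-acyclic. When $\nu(\partial)\geq0$, we consider the $\Lambda_0$-module
\[
W_\epsilon(C)=H^*(C_{>0}/C_{>\epsilon}).
\]
\end{definition}

In a $c$-acyclic complex, any $z$ with $\nu(\partial z)\geq\nu(z)+c$ has a decomposition
\begin{equation}\label{split}
z=\partial y+z',\qquad \nu(y)\geq\nu(z)-c,\qquad \nu(z')\geq\nu(\partial z)-c.
\end{equation}
To obtain it, apply the definition first to $\partial z$ and then to $z-z'$.

\begin{lemma}\label{valued}
{\rm (a)} If $(C,\partial)$ is $c$-acyclic and $\partial+t$ is a differential with $\nu(t)>c$, then $(C,\partial+t)$ is acyclic.

{\rm (b)} If $W_\epsilon(C)$ is killed by $T^c$ and $0<2c<\epsilon$, then $C$ is $2c$-acyclic.
\end{lemma}
\bproof (a) If $(\partial+t)z=0$, then (\ref{split}) applies. The cocycle $z-(\partial+t)y=z'-ty$ has valuation at least $\nu(z)+\nu(t)-c$. Repeat, and sum the resulting series.

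(b) Scale a cocycle $z$ so that $\nu(z)=2c$. Then $z\in T^cC_{>0}$, so $z=\partial y+z_1$ with $\nu(y)>0$ and $\nu(z_1)>\epsilon$. Repeat with $z_1$. Each step gains $\epsilon-2c$. \eproof

\subsection{The mirror of an integral affine manifold}

From now on $Q$ is as in Main Theorem I and has dimension $n$. Its transition maps lie in $SL(n,\ZZ)\ltimes\RR^n$. An integral affine function on a chart is $\ell(q)=\langle m,q\rangle+a$ with $m\in\ZZ^n$ and $a\in\RR$. We write $e^\ell$ for the monomial $T^az^m$. A polytope $P$ is a compact subset of a chart defined by finitely many inequalities $\ell\geq0$.

Let $\co(P)$ be the algebra of series $\phi=\sum c_\ell e^\ell$, with $c_\ell\in\CC$, in which $\min_P\ell\to\infty$. For $p\in P$, put $\nu_p(\phi)=\min\{\ell(p):c_\ell\neq0\}$. The algebra $\co(P)$ is the affinoid algebra of the preimage of $P$ under the valuation map $(\Lambda^*)^n\to\RR^n$. These affinoids glue to the smooth separated rigid space $Y$ \cite{KS}.

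A cover is a finite ordered family of small polytopes $P_i$ whose interiors cover $Q$. A simplex of its nerve $\Sigma$ is a sequence $\tau=(i_0<\dots<i_k)$ for which $P_\tau=P_{i_0}\cap\dots\cap P_{i_k}$ is non-empty. The sets $P_\tau$ are convex, so $\Sigma$ is homotopy equivalent to $Q$.

Cubes centred at the points of a maximal $r$-separated set give covers of arbitrarily small mesh with $\dim\Sigma$ bounded in terms of $Q$. Whenever we let the mesh tend to zero, we use these covers or unions of two of them. Thus $\dim\Sigma$ stays bounded.

\subsection{Twisted complexes and weights}

Let $E=(E_i)$ and $E'=(E'_i)$ be families of finitely generated graded projective $\co(P_i)$-modules. A cochain $\phi:E\to E'$ of degree $m$ assigns to each simplex $\tau=(i_0<\dots<i_k)$ a map $\phi_\tau:E_{i_k}\to E'_{i_0}$ of degree $m-k$ over $\co(P_\tau)$. Cochains compose by the cup product. Let $\hat d$ be the alternating sum over the omission of interior vertices.

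A twisted complex is a family $E$ with a cochain $a:E\to E$ of degree one such that $\hat da+a^2=0$ and each $a_{ii'}$ is a quasi-isomorphism. Twisted complexes form a differential graded category, with
\[
\nabla\phi=\hat d\phi+a'\phi-(-1)^{|\phi|}\phi a.
\]
The structure sheaf is given by $E_i=\co(P_i)$ and $a_{ii'}=1$. Its endomorphisms form the \v Cech algebra $(\check C,\check d)$.

We use the following standard fact. For any finite family of small polytopes, the homotopy category of twisted complexes is equivalent to the bounded derived category of coherent sheaves on the part of $Y$ over their union. The equivalence is compatible with restriction and refinement. It sends $E$ to its total \v Cech complex of sheaves. It is fully faithful by Tate's acyclicity theorem. It is essentially surjective by Kiehl's theorem, the regularity of $\co(P)$, and the twisted resolutions of Toledo and Tong. See \cite{TT} \cite{Wei} for the construction and \cite{BGR} for the two theorems.

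Present each $E_i$ as the image of an idempotent matrix, so that cochains are matrices of functions. If the source and target are given continuous weight functions $h$ and $h'$, define
\begin{equation}\label{weights}
\nu(\phi)=\min_\tau\,\min_{p\in P_\tau}\big(\nu_p(\phi_\tau)+h'(p)-h(p)\big).
\end{equation}
When different summands have different weights, take the minimum over the matrix blocks. Then $\nu(\phi\psi)\geq\nu(\phi)+\nu(\psi)$, and neither $\hat d$ nor refinement lowers $\nu$. We write $\co(h)$ for the structure sheaf with weight $h$, and $\check C(h'-h)$ for the valued complex of cochains $\co(h)\to\co(h')$.

\begin{definition}
A weighted complex is a finite sum $V=\bigoplus_\alpha\co(h_\alpha)[k_\alpha]$ together with a degree-one cochain $\beta:V\to V$ such that
\[
\check d\beta+\beta^2=0,\qquad\nu(\beta)>0.
\]
\end{definition}
Its transition maps $1+\beta_{ii'}$ are invertible, so it is a twisted complex.

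\subsection{Solving the Maurer--Cartan equation}

\begin{theorem}\label{doubling}
Let $\ce\in D^b(Y)$ and $M_0>0$. On a suitable cover there is a weighted complex $(V,\beta)$ with $\nu(\beta)\geq M_0$ that has $\ce$ as a direct summand.
\end{theorem}
\bproof {\it Local data.} Take a partition of unity $\rho_1,\dots,\rho_N$, with $\rho_j$ supported in the interior of a polytope $U_j$. Take a cover so fine that every $P_i$ meeting the support of $\rho_j$ lies in $U_j$. Represent $\ce$ by a twisted complex $E$.

Let $\ci_j$ be the differential ideal of cochains that vanish on each simplex all of whose vertices satisfy $P_i\subset U_j$. An element of $\ci_j$ is non-zero only on simplices $\tau$ with $\rho_j|_{P_\tau}=0$. Working modulo $\ci_j$ means restricting to the polytopes contained in $U_j$.

Over $U_j$, the object $\ce$ is a bounded complex of finitely generated projective modules. It is therefore a summand of a bounded complex of free modules. Let $G_j$ be the corresponding sum of shifted copies of $\co$ on all of $Y$. Extending cochains by zero, we obtain cochains
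\[
\Theta_j:G_j\to G_j,\quad \iota_j:E\to G_j,\quad \varpi_j:G_j\to E,\quad S_j:E\to E
\]
of degrees $1,0,0,-1$ such that
\begin{equation}\label{errors}
R_j=\check d\Theta_j+\Theta_j^2,\quad \nabla\iota_j,\quad\nabla\varpi_j,\quad
\kappa_j=\varpi_j\iota_j-1-\nabla S_j
\end{equation}
all lie in $\ci_j$. Here $\nabla$ includes the term $\Theta_j$ on $G_j$, and $\Theta_j$ is the differential of the free complex, extended by zero. Give the generators of $G_j$ in degree $k$ the constant weight $kM_1$. Choose $M_1$ so large that $\nu(\Theta_j)\geq2M_0$. Then also $\nu(R_j)\geq2M_0$. Give $E$ the weight zero.

{\it Cones.} Let $\xi$ be an odd variable of degree $-1$, subject to the Koszul sign rule. Let $A$ be $E$ or $G_j$, with curvature $R=0$ or $R=R_j$ respectively. Put
\[
K_j(A)=\xi A\oplus A,\qquad D=\nabla+\partial_\xi-\xi R.
\]
The Bianchi identity and the relation $[\partial_\xi,\xi R]=R$ give $D^2=0$. For a degree-zero cochain $\phi$, the cochain
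\[
K(\phi)=D(\xi\phi)=\phi-\xi\nabla\phi
\]
is closed, and $K(\phi\psi)=K(\phi)K(\psi)$. It follows from (\ref{errors}) that
\begin{equation}\label{retract}
K(\varpi_j)K(\iota_j)=1+D(S_j+\xi\kappa_j).
\end{equation}

Let $M>0$ be a parameter. Put $h_0=0$ and $h_j=NM(\rho_1+\dots+\rho_j)$. In $K_j(A)$, add the weight $h_{j-1}-jM$ to the summand $\xi A$, and the weight $h_j-jM+M_0$ to the summand $A$.

The terms of $K(\iota_j)$, $K(\varpi_j)$ and $S_j+\xi\kappa_j$ that contain $\xi$ lie in $\ci_j$. Hence they are supported where $h_j=h_{j-1}$. The other terms preserve the two summands, so the added weights cancel in (\ref{weights}). Therefore all three cochains have valuation at least $-C$, with $C$ independent of $M$. For the same reasons, and because $h_j\geq h_{j-1}$,
\begin{equation}\label{local beta}
\nu(\Theta_j+\partial_\xi-\xi R_j)\geq M_0\quad\mbox{on }K_j(G_j).
\end{equation}

{\it Closing the circle.} Let $K=\bigoplus_jK_j(E)$ and $V=\bigoplus_jK_j(G_j)$. Let $t:K\to K$ send $\xi E\subset K_j(E)$ to $E\subset K_{j-1}(E)$ by $-\partial_\xi$, with indices taken modulo $N$. Then $(K,D+t)$ is the tensor product of $E$ with the cellular chain complex of a circle with $N$ edges. So it represents $\ce\oplus\ce[1]$.

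The map $t$ raises the weight by exactly $M+M_0$. This includes the case $j=1$, because $h_N=NM$. After enlarging $C$, we have $\nu(t)\geq M-C$.

Let $\iota:K\to V$, $\varpi:V\to K$ and $S:K\to K$ be the direct sums of the cochains in (\ref{retract}), so that $\varpi\iota=1+DS$. For large $M$ the series $B=(1-tS)^{-1}t$ converges, and $\nu(B)\geq M-C$. It satisfies
\[
DB+B\varpi\iota B=0.
\]
Indeed, multiplying by $1-tS$ on the left and $1-St$ on the right turns this into $Dt+t^2=0$. Hence $D+\iota B\varpi$ is a differential on $V$.

The perturbation lemma \cite{Crainic} gives closed maps $\iota(1+BS)$ and $(1+SB)\varpi$ between $(K,D+t)$ and $(V,D+\iota B\varpi)$. Their composite on $K$ is homotopic to the identity through $S+SBS$. These identities use only $\varpi\iota=1+DS$. Thus $\ce\oplus\ce[1]$ is a summand of $(V,\beta)$, where
\[
\beta=\bigoplus_j(\Theta_j+\partial_\xi-\xi R_j)+\iota B\varpi.
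\]
By (\ref{local beta}), $\nu(\beta)\geq M_0$ once $M\geq M_0+3C$. \eproof

\subsection{Morse theory of the \v Cech complex}

Let $\mathbb{A}\to Q$ be the covering space of germs of integral affine functions. A smooth function $f$ on $Q$ defines a function $g(\ell,q)=\ell(q)+f(q)$ on $\mathbb{A}$. Up to adding constants to $\ell$, its critical points are the points of $Q$ at which $df$ is integral.

\begin{lemma}\label{morse}
Suppose that $df$ is integral at $N$ points, and that the corresponding critical points are non-degenerate. Let $\epsilon>0$ be small in terms of $f$, and let $c>0$. For all sufficiently fine covers there is a $\Lambda_0$-linear map
\[
W_\epsilon(\check C(f))\to(\Lambda_{>0}/\Lambda_{>\epsilon})^N
\]
whose kernel and cokernel are killed by $T^c$. For $f=0$, the same holds with $N=0$ for the summand of $\check C(0)$ spanned by the $e^\ell$ with $\ell$ non-constant.
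\end{lemma}
\bproof Let $\cg_a$ be the direct image on $Q$, with proper supports, of the constant sheaf on the open set $\{g>a\}$. Let $\cg=\cg_0/\cg_\epsilon$. For a polytope $P$,
\[
H^*(P,\cg_a)=\bigoplus_\ell H^*\big(P,\,P\cap\{\ell+f\leq a\}\big).
\]
The degree-zero part is spanned by the $e^\ell$ with $\min_P(\ell+f)>a$. Suppose that $f$ oscillates by at most $c'$ on $P$. The convex set $P\cap\{\ell+\min_Pf\leq a\}$ lies between the sublevel sets of $\ell+f$ at $a$ and at $a+c'$. So $T^{c'}$ kills the higher cohomology. Therefore the cone of
\[
H^0(P,\cg_0)/H^0(P,\cg_\epsilon)\to R\Gamma(P,\cg)
\]
has cohomology killed by $T^{2c'}$.

As $P$ runs over the $P_\tau$, the left sides form the complex $\check C(f)_{>0}/\check C(f)_{>\epsilon}$. The right sides form $R\Gamma(Q,\cg)$, by Mayer--Vietoris. The total cone has cohomology killed by $T^{2c'(\dim\Sigma+1)}$, and $c'$ tends to zero with the mesh.

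It remains to compute $H^*(Q,\cg)=H^*_c(\{0<g\leq\epsilon\})$. Use a metric pulled back from $Q$. Outside small disjoint balls around the critical points, $|dg|$ is bounded below. Hence for small $\epsilon$, gradient trajectories in $\{0<g\leq\epsilon\}$ are uniformly short, and none joins two critical points.

The descending discs of the critical points in this region form a closed subset, which is a locally finite disjoint union of open discs. The upward flow maps the complement to the level $g=\epsilon$, and the fibres are half-open intervals. So the complement has no compactly supported cohomology. We obtain one copy of $\CC$ for each of the $N$ points and each critical value in $(0,\epsilon]$, and $T^a$ raises the value by $a$. This is the stated module.

For the last assertion, discard the components of $\mathbb{A}$ on which $\ell$ is constant. \eproof

\section{The Fukaya Category and the Mirror Functor}

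In this section we define the Fukaya category, construct a functor to twisted complexes, and estimate its effect on valuations.

\subsection{Branes and bounding cochains}

Let $\pi:X=T^*Q/T^*_\ZZ Q\to Q$ be the projection, with fibres $F_q$. In affine coordinates, $\omega=\sum dq_j\wedge d\theta_j$ with $\theta\in\RR^n/\ZZ^n$. For a smooth function $h$ on $Q$, let $\sigma_h$ be the Lagrangian section $\theta=-dh$. Since $Q$ is aspherical, the groups $\pi_2(X)$, $\pi_2(X,F_q)$ and $\pi_2(X,\sigma_h)$ vanish.

A brane is a closed connected embedded Lagrangian $L$ with three pieces of data: a grading relative to the fibres, a spin structure, and a tame almost complex structure $J_L$ for which $L$ bounds no non-constant holomorphic disc. A fibre may also carry a rank-one local system with holonomy of valuation zero. Sections and fibres take their spin structures from $Q$. They are graded so that $CF(F_q,\sigma_h)$ is canonically $\Lambda$ in degree zero.

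Fix a countable set $\cs\ni0$ of smooth functions, dense in $C^0(Q)$, whose sections are pairwise transverse.

We use Seidel's construction \cite{Seidel} of the operations $\mu^d$, with almost complex structure $J_L$ along boundary components labelled by $L$. Generators have valuation zero. A solution $u$ has weight $\pm T^{\Et(u)}$ times its holonomy. The topological energy $\Et(u)$ differs from the geometric energy $\Eg(u)\geq0$ by the integral of the curvature of the Hamiltonian term.

Fix $\delta>0$, and take all Floer Hamiltonians bounded by $\delta/10$. For distinct $h,h'\in\cs$, take the Hamiltonian to be zero. For the pair $(\sigma_h,\sigma_h)$, take the pull-back of a $C^1$-small Morse function on $Q$. As in \cite{Amb}, form the Hamiltonian term on a disc by cutting off the Floer Hamiltonians along the strip-like ends and gluing necks, and then adding an arbitrarily small perturbation for transversality. A disc with $d$ inputs has fewer than $2d$ ends and necks. Each contributes at most $\delta/5$ to the curvature. Hence $\nu(\mu^1)\geq0$, and
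\begin{equation}\label{mu}
\nu(\mu^d(x_d,\dots,x_1))\geq\sum_j\nu(x_j)-d\delta.
\end{equation}

Below, $O(\delta)$ denotes a quantity bounded by a universal multiple of $\delta$. Let $\eta$ be a sufficiently large universal multiple of $\delta$, so that it exceeds all the finitely many such losses. Since $\delta$ is arbitrary, $\eta$ may be as small as we wish.

\begin{definition}\label{def fuk}
A section complex is a finite sum $Z=\bigoplus_\alpha\sigma_{h_\alpha}[k_\alpha]$, with $h_\alpha\in\cs$, together with $b\in CF^1(Z,Z)$ such that
\[
\nu(b)\geq\eta,\qquad m(b):=\sum_{d\geq1}\mu^d(b,\dots,b)=0.
\]
The $A_\infty$-category $\cf(X)$ has branes and section complexes as objects. Its operations are obtained by inserting the cochains $b$ in all possible ways. The category $D\cf(X)$ is the idempotent completion of its cohomology category. The subcategory $\cc\subset D\cf(X)$ consists of the summands of section complexes.
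\end{definition}

The series converge by (\ref{mu}). The matrix $b$ is not required to be triangular. We shall see that the cohomology category has units, and that adjoining mapping cones would add no new objects.

\subsection{Strips with a moving fibre}

Fix a finite set $\cl$ of branes, each meeting every fibre in a finite set. Take a cover of mesh at most $r$. Choose points $q_i\in P_i$ such that $F_{q_i}$ is transverse to all members of $\cl$. Let $\chi$ be a smooth monotone step function from $0$ to $1$ whose derivative has compact support.

Given a simplex $\tau=(i_0<\dots<i_k)$ and real numbers $s_1\leq\dots\leq s_k$, put
\[
q(s)=q_{i_0}+\sum_{j=1}^k\chi(s-s_j)(q_{i_j}-q_{i_{j-1}}).
\]
When $s_j=s_{j+1}$, the vertex $i_j$ drops out of this formula.

Consider maps $u$ from the strip $\RR\times[0,1]$ with $d\geq0$ punctures on its upper boundary. We require $u(s,0)\in F_{q(s)}$. The upper boundary lies on $L_0,\dots,L_d\in\cl$, read from right to left. The map is asymptotic to generators $x_1,\dots,x_d$ at the punctures, to $y_+\in F_{q_{i_k}}\cap L_0$ at $s=+\infty$, and to $y_-\in F_{q_{i_0}}\cap L_d$ at $s=-\infty$. The punctures and the $s_j$ vary, modulo simultaneous translation.

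Choose Floer equations on these domains, by induction on $d+k$, with the following properties.
\begin{enumerate}
\item They are consistent with the data defining $\mu^d$ and with the breaking of strips. On the face $s_j=s_{j+1}$ they agree with the data for the simplex with $i_j$ omitted.
\item The Hamiltonian term vanishes outside the half-discs of radius $1/2$ around the punctures. Its total curvature is at most $d\delta$.
\item Outside these half-discs the almost complex structures are uniformly tame, with bounds depending only on the set of labels $L_j$.
\end{enumerate}
Property 2 is arranged as in (\ref{mu}), placing the ends and necks of colliding punctures inside the half-discs. Transversality is achieved by perturbing the almost complex structure when $d=0$, and by a small Hamiltonian perturbation in the half-discs when $d>0$.

For each $y\in F_{q_i}\cap L$, choose a real affine function $c_y$ whose slope is congruent to $-\theta(y)$ modulo $\ZZ^n$. For $L=\sigma_h$, take the first-order Taylor polynomial of $h$ at $q_i$. Let $\lambda_p=\sum_j(q_j-p_j)d\theta_j$, a local primitive of $\omega$. For $p\in P_\tau$, define
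\begin{equation}\label{ell}
\ell_u(p)=\Et(u)-\int_{\RR\times\{0\}}u^*\lambda_p+c_{y_+}(p)-c_{y_-}(p).
\end{equation}
The slope of $\ell_u$ is integral, by the choice of the $c_y$. By Stokes' theorem, $\ell_u$ is constant in families. It is additive under the breaking of strips, and attaching a disc $u'$ at a puncture adds $\Et(u')$.

\subsection{The energy estimate}

\begin{lemma}\label{estimate}
There is a constant $C$, depending only on $\cl$, such that for small $r$, every solution $u$ and every $p\in P_\tau$,
\[
\Big|\int_{\RR\times\{0\}}u^*\lambda_p\Big|\leq Cr\,(\Eg(u)+d+1).
\]
\end{lemma}
\bproof Fix $q^0\in Q$. The union of the members of $\cl$ meets $F_{q^0}$ in a finite set. Choose maps $\psi_j:\RR^n/\ZZ^n\to\RR/\ZZ$ that are homotopic to $\theta_j$ and locally constant near this set. Let $\varrho$ be a cut-off function on $Q$ equal to one near $q^0$. Then $\zeta_j=\varrho\,d\psi_j$ is a one-form on $X$.

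There are a neighbourhood $U$ of $q^0$, on which $\varrho=1$, and a number $c>0$ with the following property. Any path of length less than $c$ from $\pi^{-1}(U)$ to a member of $\cl$ lies in an open set on which all $\zeta_j$ vanish. Finitely many such $U$ cover $Q$. For small $r$, one of them contains $P_\tau$ and the path $q(s)$.

The difference $\theta_j-\psi_j$ lifts to a bounded real function. The total variation of $q(s)$ and the distance $|q(s)-p|$ are at most $Cr$. Integration by parts therefore shows that replacing $d\theta_j$ by $\zeta_j$ changes the integral by at most $Cr$.

Let $I\subset\RR$ be the set of $s$ for which either the segment $\{s\}\times[0,1]$ meets one of the half-discs, or its image has length at least $c$. By properties 2 and 3 and the Cauchy--Schwarz inequality,
\[
|I|\leq d+C\Eg(u).
\]
Let $\kappa(t)$ be a cut-off function with $\kappa(0)=1$ that vanishes for $t\geq1/2$. Apply Stokes' theorem to
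\[
\kappa(t)\sum_j(q_j(s)-p_j)\,u^*\zeta_j .
\]
This form and its differential vanish for $s\notin I$, and in particular near both ends. Since $|\dot q|\leq Cr$, its integral over the lower boundary is at most
\[
Cr\int_{I\times[0,1/2]}\big(|du|+|du|^2\big)
\leq Cr\big(|I|^{1/2}\Eg(u)^{1/2}+\Eg(u)\big).
\]
Here we used that the Hamiltonian term vanishes for $t\leq1/2$. The estimate follows. \eproof

For small $r$, we conclude from (\ref{ell}) that
\begin{equation}\label{positive}
\ell_u(p)+c_{y_-}(p)-c_{y_+}(p)\geq\tfrac12\Eg(u)-d\delta-Cr(d+1).
\end{equation}
In particular, a bound on $\min_{P_\tau}\ell_u$ bounds the energy. There is no bubbling, so Gromov compactness applies.

Let $\Phi(L)_i$ be the free $\co(P_i)$-module on $F_{q_i}\cap L$, and give the generator $y$ the weight $c_y$. Define cochains by counting rigid solutions, with their signs and holonomies:
\[
\Phi^d(x_d,\dots,x_1)_\tau\,(y_+)=\sum_u\pm e^{\ell_u}\,y_- .
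\]
The sum converges in $\co(P_\tau)$ by (\ref{positive}). The parameter space has dimension $d+k-1$, so $\Phi^d$ has degree $1-d$.

The ends of the one-dimensional moduli spaces are the faces $s_j=s_{j+1}$, the broken strips, and the discs splitting off at the punctures. Counting them gives
\begin{equation}\label{functor}
\hat d\,\Phi^d+\sum_{j=0}^d\pm\Phi^{d-j}\,\Phi^j=\sum\pm\Phi(\dots,\mu(\dots),\dots).
\end{equation}
For $d=0$ this says that $a=\Phi^0$ satisfies $\hat da+a^2=0$. The maps $a_{ii'}$ are continuation maps. The reversed path supplies homotopy inverses, which converge by the same estimate. So $\Phi(L)$ is a twisted complex. For $d\geq1$, equation (\ref{functor}) says that $\Phi$ is an $A_\infty$-functor.

Now let $L=\sigma_h$ and $d=0$. A strip lifts to the cotangent bundle of the universal cover of $Q$. There $\lambda_p$ is globally defined, and its restriction to the graph of $-dh$ is $d(\langle q-p,\theta\rangle+h)$. This primitive takes the value $c_y(p)$ at $y$. Stokes' theorem gives $\ell_u=0$.

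The map $a_{ii'}$ is therefore the continuation isomorphism of rank-one complexes over $\ZZ$, which is $1$ in the canonical generators. The other components of $a$ vanish for degree reasons. Moreover, $c_y-h$ tends uniformly to zero with $r$, so we may use $h$ as the weight. We have proved the first part of the following.

\begin{proposition}\label{phi}
For all sufficiently fine covers, $\Phi$ is an $A_\infty$-functor from the branes in $\cl$ to twisted complexes, with $\Phi(\sigma_h)=\co(h)$ and
\begin{equation}\label{phi bound}
\nu(\Phi^d(x_d,\dots,x_1))\geq\sum_j\nu(x_j)-2d\delta\qquad(d\geq1).
\end{equation}
It extends to section complexes built from $\cl$. Up to isomorphism, the induced functor to $D^b(Y)$ is independent of the cover and of the data on strips.
\end{proposition}
\bproof By (\ref{phi bound}), the series obtained by inserting bounding cochains converge. The image of $(Z,b)$ is the weighted complex with $\beta=\Phi_*b:=\sum_{d\geq1}\Phi^d(b,\dots,b)$.

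Given two choices, take the disjoint union of the two covers, and extend the data to the simplices with vertices in both. The resulting functor restricts to each of the given ones. Restriction to a subcover commutes with the equivalences to $D^b(Y)$. \eproof

Exhausting a countable set of such branes by finite subsets, we obtain one functor $\Phi$ to $D^b(Y)$. It is defined on the cohomology category of these branes and of the section complexes built from them.

\subsection{The linear term}

\begin{proposition}\label{linear}
Let $h,h'\in\cs$. If the cover is sufficiently fine, and the Hamiltonian terms on strips with one puncture between distinct sections are sufficiently small, then
\[
\Phi^1:CF(\sigma_h,\sigma_{h'})\to\check C(h'-h)
\]
is an $O(\delta)$-equivalence.
\end{proposition}
\bproof {\it The case $h=h'$.} The generators are the critical points $x$ of the Floer Hamiltonian $H$. The Stokes computation above shows that $\ell_u$ is the constant $\pm H(x)$. After rescaling each generator by $T^{\mp H(x)}$, the map $\Phi^1$ is thus the scalar extension of a map of finite complexes over $\CC$,
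\[
CF(\sigma_h,\sigma_h;\CC)\to C^*(\Sigma;\CC).
\]
The same counts define this map with coefficients in any local system $\mathcal W$ on $Q$. The source computes $H^*(Q;\mathcal W)$, by the usual identification of Floer cohomology in the absence of discs, and so does the target. We obtain a natural endomorphism of $H^*(Q;-)$ that commutes with connecting homomorphisms.

Gluing the disc that defines the unit to a strip with $k=0$ gives a continuation strip, so this endomorphism is the identity in degree zero. Since $Q$ is aspherical, $H^*(Q;-)$ is group cohomology, a universal $\delta$-functor. Hence the endomorphism is the identity in all degrees.

It follows that $\Phi^1$ is an $O(\delta)$-equivalence onto the summand $C^*(\Sigma;\Lambda)$ of $\check C(0)$. The complementary summand is $\delta$-acyclic by Lemmas \ref{morse} and \ref{valued}(b).

Let $\Tr:\check C(0)\to\Lambda$ be the projection to $C^*(\Sigma;\Lambda)$ followed by evaluation on an integral fundamental cycle. It kills coboundaries, and $\nu(\Tr)\geq0$. The Floer complex has no generators above degree $n$. So we have also shown that $\Tr\circ\Phi^1$ is a non-zero complex multiple of the Floer counit, which counts discs with one input.

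{\it The case $h\neq h'$.} Put $A=CF(\sigma_h,\sigma_{h'})$ and $A'=CF(\sigma_{h'},\sigma_h)$. Both have the $N$ intersection points as a basis. Fix a continuation equation without Hamiltonian term that defines the duality pairing $A'\otimes A\to\Lambda$. Choose $\epsilon$ as in Lemma \ref{morse} for $f=h'-h$. Take it smaller than the energy of every non-constant solution of this equation and of the two Floer equations. Modulo $T^\epsilon$, the differentials then vanish, and the matrix of the pairing is diagonal with entries $\pm1$.

Choose $\delta'\leq\delta$ much smaller than $\epsilon$. Take the cover and the Hamiltonian terms so that $\nu(\Phi^1)\geq-2\delta'$ on $A$ and $A'$. For this proof only, choose new data of size $\delta'$ for $CF(\sigma_h,\sigma_h)$, for the product $\mu^2$ on $A'\otimes A$, and for the corresponding maps $\Phi^1$ and $\Phi^2$. These choices do not affect $\Phi^1$ on $A$ or $A'$.

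By (\ref{functor}), the pairing $\Tr(\Phi^1x'\cdot\Phi^1x)$ is homotopic up to sign to $\Tr\,\Phi^1\mu^2(x',x)$. By the first case and gluing, the latter is homotopic to a non-zero complex multiple of the duality pairing. Both homotopies have valuation at least $-O(\delta')$, and they enter only through the differentials of $A$ and $A'$. Hence
\begin{equation}\label{pairing}
\big(\Tr(\Phi^1x'\cdot\Phi^1x)\big)_{x',x}
\mbox{ is diagonal with entries in $\CC^*$, modulo }T^{\epsilon-O(\delta')}.
\end{equation}

The map $\phi=T^{2\delta'}\Phi^1$ does not lower valuations. It induces
\[
\phi_*:W_\epsilon(A)=(\Lambda_{>0}/\Lambda_{>\epsilon})^N\to W_\epsilon(\check C(f)).
\]
Suppose that $x\in A_{>0}$ and $\phi(x)=\check dy+z$, with $\nu(y)>0$ and $\nu(z)>\epsilon$. For each basis element $x'$ of $A'$,
\[
\Tr(\Phi^1x'\cdot\phi(x))=\pm\Tr(\Phi^1\mu^1x'\cdot y)+\Tr(\Phi^1x'\cdot z)
\]
has valuation at least $\epsilon-O(\delta')$. By (\ref{pairing}), $\nu(x)\geq\epsilon-O(\delta')$. So the kernel of $\phi_*$ is killed by $T^{O(\delta')}$.

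Compose $\phi_*$ with the map of Lemma \ref{morse}, taking $c=\delta'$. There are maps in both directions between $\Lambda_{>0}/\Lambda_{>\epsilon}$ and $\Lambda_0/T^\epsilon$ whose kernels and cokernels are killed by $T^{2\delta'}$. Composing with these, we obtain a square matrix over $\Lambda_0/T^\epsilon$ whose kernel is killed by $T^{O(\delta')}$. By the Smith normal form over the valuation ring $\Lambda_0$, its kernel and cokernel are isomorphic. Therefore the cokernel of $\phi_*$ is also killed by $T^{O(\delta')}$.

The same is then true of $W_\epsilon$ of the cone of $\phi$. By Lemma \ref{valued}(b), that cone is $O(\delta')$-acyclic. So is the cone of $\Phi^1$, which differs from it by a rescaling. \eproof

\section{Mirror Images}

We now prove the equivalence, first for section complexes and then for embedded branes, and apply it to Kodaira surfaces.

\subsection{From sheaves to Lagrangian sections}

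\begin{theorem}\label{sections}
The functor $\Phi$ induces an equivalence $\cc\simeq D^b(Y)$.
\end{theorem}
\bproof Any two section complexes involve finitely many sections. Choose the data so that Proposition \ref{linear} holds for all pairs of them. Inserting the bounding cochains changes the differential on the cone of $\Phi^1$ by an operator of valuation at least $\eta-O(\delta)$, by (\ref{mu}) and (\ref{phi bound}). Lemma \ref{valued}(a) shows that the cone remains acyclic. So $\Phi$ is fully faithful on section complexes. In particular, their cohomology category has units. Since $D^b(Y)$ is idempotent complete, $\Phi$ extends to a fully faithful functor on $\cc$.

Let $\ce\in D^b(Y)$. Apply Theorem \ref{doubling} with $M_0=2\eta+2$. Replace each weight by an element of $\cs$ within distance one of it. This does not change the underlying twisted complex, and afterwards $\nu(\beta)\geq2\eta$. Let $Z$ be the corresponding sum of shifted sections.

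Take a refinement of the cover on which Propositions \ref{phi} and \ref{linear} hold for these sections. Order it so that the refinement map is monotone, and pull $\beta$ back. We look for $b\in CF^1(Z,Z)$ and a degree-zero cochain $\gamma:V\to V$, both of valuation at least $\eta$, such that
\[
R_1:=m(b)=0,\qquad R_2:=\check d\gamma+\beta(1+\gamma)-(1+\gamma)\Phi_*b=0.
\]
These equations say that $(Z,b)$ is a section complex, and that the invertible cochain $1+\gamma$ is an isomorphism from $\Phi(Z,b)$ to $(V,\beta)$.

Regard $(b,\gamma)$ and $R=(R_1,R_2)$ as elements of consecutive degrees in the cone of $\Phi^1$, with differential $\partial$. Then $R$ is the sum of $(0,\beta)$, the term $\partial(b,\gamma)$, and terms that are at least quadratic in $(b,\gamma,\beta)$. Write $\mu^1_b$ and $\Phi^1_b$ for the operations with $b$ inserted. With the usual sign conventions for bounding cochains, the $A_\infty$-relations give
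\[
\mu^1_b(R_1)=0,\qquad
\check dR_2+\beta R_2+R_2\,\Phi_*b=-(1+\gamma)\,\Phi^1_b(R_1).
\]
Thus $\nu(\partial R)\geq\nu(R)+\eta-O(\delta)$ whenever $\nu(b),\nu(\gamma)\geq\eta$.

Start from $(b,\gamma)=(0,0)$, where $\nu(R)\geq2\eta$. By (\ref{split}), write $R=\partial y+R'$ with
\[
\nu(y)\geq\nu(R)-O(\delta),\qquad\nu(R')\geq\nu(R)+\eta-O(\delta).
\]
Replace $(b,\gamma)$ by $(b,\gamma)-y$. Its valuation is still at least $\eta$. The new value of $R$ is $R'$ plus terms of valuation at least $\nu(y)+\eta-O(\delta)$. So $\nu(R)$ has increased by at least $\eta-O(\delta)>0$. The iteration converges to a solution.

Hence $\ce$ is a summand of $\Phi(Z,b)$. The corresponding idempotent lifts by full faithfulness. \eproof

\subsection{Embedded Lagrangians}\label{embedded}

\begin{lemma}\label{duality}
There are traces $\int_Z:HF^n(Z,Z)\to\Lambda$, for all objects $Z$ of $\cf(X)$, such that the pairings
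\[
HF^{n-*}(Z',Z)\otimes HF^*(Z,Z')\to\Lambda,\qquad y\otimes x\mapsto{\textstyle\int_Z}\,yx
\]
are graded symmetric and non-degenerate.
\end{lemma}
\bproof On branes this is the weak Calabi--Yau structure \cite{Seidel} \cite{Sheridan}. It is the functional on Hochschild chains that counts discs with boundary inputs, no output, and one unconstrained interior marked point. Choose its Hamiltonian terms as before, so that it satisfies (\ref{mu}). We may then insert bounding cochains. This gives traces on all objects, and they are graded symmetric because commutators are Hochschild boundaries.

Before the insertion, the map $CF(Z,Z')\to CF(Z',Z)^\vee[-n]$ is homotopic to a continuation map. This map, its inverse and the homotopies involve Hamiltonians of size at most $\delta$. So it is an $O(\delta)$-equivalence. The insertion changes the differential on its cone by terms of valuation at least $\eta-O(\delta)$. Apply Lemma \ref{valued}(a). \eproof

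The unit $e$ of $HF(Z,Z)$ satisfies $\int yxe=\int yx=\int eyx$. By non-degeneracy, it acts as the identity on all morphisms to and from $Z$. So the whole cohomology category is unital. The traces restrict to direct summands.

The next result uses Abouzaid's theorem \cite{Ab1}. It states that when $\pi_2(Q)=0$, the family Floer functor is faithful on closed embedded graded Lagrangians that bound no holomorphic discs. That functor assigns to $L$ a perfect complex whose derived fibres compute the Floer cohomology of $L$ with the torus fibres, equipped with unitary rank-one local systems. Since $HF^0(L,L)=\Lambda$, the complex is non-zero. Therefore $L$ has non-zero Floer cohomology with at least one such fibre.

\begin{theorem}\label{branes}
Every brane is isomorphic to an object of $\cc$. Consequently $D\cf(X)\simeq\cc\simeq D^b(Y)$.
\end{theorem}
\bproof We first show that a brane $L$ lies in $\cc$ if $HF(Z,L)\neq0$ for some $Z\in\cc$.

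After a Hamiltonian isotopy, which also transports $J_L$, we may assume that $L$ meets every fibre in a finite set. Indeed, these intersections are locally the critical sets of an $n$-parameter generating family, and a generic such family has only isolated critical points \cite{AGV}. So $\Phi$ is defined on $L$ as well as on $\cc$. Composing with the inverse of the equivalence in Theorem \ref{sections}, we obtain a functor $R$ with values in $\cc$. We may take it to be the identity on $\cc$.

Let $L'=RL$. By Lemma \ref{duality} there are degree-zero morphisms $f:L'\to L$ and $g:L\to L'$ such that
\[
{\textstyle\int_{L'}}\,yf={\textstyle\int_{L'}}Ry,\qquad
{\textstyle\int_{L'}}\,gx={\textstyle\int_{L'}}Rx
\]
for all $y\in HF^n(L,L')$ and $x\in HF^n(L',L)$. Taking $x=fw$ with $w\in HF^n(L',L')$ shows that $gf=Rf$.

Now let $Z\in\cc$, and let $x:Z\to L$ and $y:L\to Z$ have complementary degrees. Then
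\[
{\textstyle\int_Z}\,y\,f\,Rx=\pm{\textstyle\int_{L'}}(Rx\;y)f
=\pm{\textstyle\int_{L'}}Rx\,Ry={\textstyle\int_Z}R(yx)={\textstyle\int_Z}\,yx .
\]
Hence $x=f\,Rx$. Our assumption on $L$ now gives $f\neq0$. The case $x=f$ gives $f=f\,Rf=fgf$. Thus $fg$ is a non-zero element of $HF^0(L,L)=\Lambda$, and so is invertible. Therefore $L$ is a summand of $L'$ and lies in $\cc$.

A fibre with any local system meets the zero section transversally in one point. So all fibres lie in $\cc$. By Abouzaid's theorem every other brane has non-zero Floer cohomology with one of them, and therefore lies in $\cc$ too. \eproof

This completes the proof of Main Theorem I. On section complexes the equivalence is induced by cohomologically fully faithful $A_\infty$-functors to twisted complexes. Hence all mapping cones are already present in $D\cf(X)$.

\subsection{Kodaira surfaces}\label{kodaira}

Let $Q$ be the quotient of $\RR^2$ by the commuting maps
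\[
(q_1,q_2)\mapsto(q_1+a_1,\,q_2+kq_1),\qquad(q_1,q_2)\mapsto(q_1,\,q_2+a_2).
\]
It is a torus, so Main Theorem I applies. Taking valuations of $z$ and $w$ shows that its mirror $Y$ is the surface of Main Theorem II. This is a principal bundle of degree $k$ over the Tate curve $\Lambda^*/T^{a_1\ZZ}$, with fibre $\Lambda^*/T^{a_2\ZZ}$. Its global one-forms are the multiples of $dz/z$, while $H^1(Y,\co)=H^1(Q;\Lambda)$ has dimension two by Lemmas \ref{morse} and \ref{valued}(b). So $Y$ is not projective.

Giving $T$ a real value in $(0,1)$, the same formulas define a complex primary Kodaira surface of degree $k$. As a smooth manifold it is the linear torus bundle over $Q$ with monodromy $\left(\begin{smallmatrix}1&0\\k&1\end{smallmatrix}\right)$ along the first generator and trivial monodromy along the second. The manifold $X$ is the bundle with the inverse transpose monodromy. These two matrices are conjugate in $SL(2,\ZZ)$, so $X$ is diffeomorphic to the complex surface.

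The one-forms
\[
e^1=dq_1,\quad e^2=d\theta_2,\quad
e^3=d\theta_1+\frac{k}{a_1}q_1\,d\theta_2,\quad
e^4=dq_2-\frac{k}{a_1}q_1\,dq_1
\]
descend to $X$. They are closed, except that $de^3=(k/a_1)\,e^1\wedge e^2$. They form an invariant coframe for the product of the Heisenberg group with $\RR$, and
\[
\omega=e^1\wedge e^3-e^2\wedge e^4 .
\]
After rescaling the coframe, this is a member of Poon's family of mirror symplectic forms \cite{Poon}.

Finally, let $L\subset X$ be a closed embedded graded Lagrangian surface. It is orientable, hence spin. Simple holomorphic discs on $L$ have Maslov index zero, and so have expected dimension $-1$. By Lazzarini's decomposition theorem \cite{Laz}, $L$ bounds no non-constant disc for a generic almost complex structure. Each component of $L$ is therefore a brane. This proves Main Theorem II.

The higher-dimensional Kodaira manifolds of \cite{Poon} arise in the same way. Take the quotient of $\RR^{m+1}$ by a translation in $q_0$ and by the $m$ maps that add $kq_j$ to $q_0$ and a positive constant to $q_j$. The base is again a torus. Main Theorem I therefore identifies the derived category of the resulting Kodaira manifold over $\Lambda$ with the Fukaya category of $T^*Q/T^*_\ZZ Q$.

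\end{document}
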